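# Closed geodesics of real analytic metrics: their number can grow arbitrarily fast, at all large lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a function $a:(0,\infty)\to(0,\infty)$ which is nondecreasing, we prove that every closed real analytic manifold of dimension at least two carries a real analytic Riemannian metric with at least $a(T)$ hyperbolic closed geodesics of length at most $T$, for all sufficiently large $T$. (In negative curvature the growth is always exponential.)

On a surface the metric can be found in the conformal class of any given analytic metric. This answers, for geodesic flows, Arnold's question on the growth of the number of periodic orbits of analytic systems. The main tool is a right inverse for the first variation of an invariant torus, which uses only globally analytic conformal factors and loses an arbitrarily small amount of analyticity.

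## 1. Introduction

### 1.1. Fast growth on surfaces

By a theorem of Margulis [14], a closed manifold of negative curvature has about $e^{hT}/T$ closed geodesics of length at most $T$, where $h$ is the topological entropy. For an arbitrary real analytic metric $g$ on a closed manifold, let
$$N_g(T)=\#\{\text{geometrically distinct prime hyperbolic closed geodesics of length}\le T\}.$$
This number is finite, because a compact semianalytic set has finitely many components. We ask how fast it can grow.

The question goes back to Artin and Mazur [2], who proved an exponential bound on isolated periodic points for a dense set of smooth maps. Kaloshin [11] showed that arbitrarily fast growth is locally generic for $C^r$ diffeomorphisms; see also Berger [5] for families. Arnold [1] asked what happens in the analytic category. Asaoka [3] obtained arbitrarily fast growth, along a subsequence of periods, for analytic area-preserving diffeomorphisms of surfaces.

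For geodesic flows, Burns and Paternain [6] constructed $C^\infty$ metrics with arbitrarily fast growth of the number of geodesic arcs between two points. Canzani and Galkowski [7] proved stretched exponential upper bounds on closed geodesics for most metrics. We know of no earlier analytic metric for which $N_g$ grows faster than exponentially.

From now on $a:(0,\infty)\to(0,\infty)$ is an arbitrary nondecreasing function.

**Theorem 1 (Fast growth in every conformal class).** *Let $g_0$ be a real analytic metric on a closed surface $M$. There are a real analytic metric $g$ conformal to $g_0$ and a number $T_0$ such that*
$$N_g(T)\ge a(T)\qquad\text{for all }T\ge T_0 .$$

*Remark 1.* The bound holds at every large length, and not only along a subsequence. To obtain this we work with two invariant tori and use them in turn.

*Remark 2.* As in [3], we turn a KAM curve into a curve of periodic points and then break it into many hyperbolic orbits. Periodic curves of analytic billiards were produced by Kaloshin and Zhang [12]. The corrections are then summed, each one staying below the stability threshold of its predecessors, as is done for zeroes of polynomials in [10, 4].

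The new difficulty is that our tori project to annuli, while the only available perturbations are functions analytic on all of $M$. Since there are infinitely many steps, each step may lose only an arbitrarily small part of the domain of analyticity. Lemma 3 achieves this with Faber polynomials adapted to the current torus.

### 1.2. Higher dimensions

Our second result shows that neither dimension nor topology imposes any restriction.

**Theorem 2 (Fast growth on every manifold).** *Every closed real analytic manifold of dimension at least two carries a real analytic metric $g$ with $N_g(T)\ge a(T)$ for all sufficiently large $T$.*

Taking $a(T)=e^{T^2}$ gives the following.

**Corollary 1.** *Every such manifold carries a real analytic metric for which the series $\sum_\gamma e^{-s\,\mathrm{length}(\gamma)}$, over prime hyperbolic closed geodesics, diverges for every real $s$.*

*Remark 3.* These are existence statements. We do not claim that the metrics are generic, or that their other closed geodesics are nondegenerate.

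## 2. Breaking invariant tori: proof of Theorem 1

### 2.1. A model and a family of metrics

We write $h^*(z)=\overline{h(\bar z)}$, and the dot product on $\mathbb C^2$ is bilinear. Suitably parametrized, the geodesics of $\Lambda(x,y)(dx^2+dy^2)$ are the solutions of
$$\ddot q=\tfrac12\nabla\Lambda(q),\qquad \dot q\cdot\dot q=\Lambda(q),\tag{2.1}$$
and their length is $\int\Lambda\,dt$.

Our model is $\Lambda=1-y^2$ on $\mathbb A=(\mathbb R/2\pi\mathbb Z)\times[-\frac9{10},\frac9{10}]$. For $c$ near $c_*=1/\sqrt2$ it has the arcs
$$t\mapsto\Big(x+c\,(t+\tfrac\pi4),\ \sqrt{1-c^2}\,\sin(t+\tfrac\pi4)\Big),\qquad t\in I=[-\tfrac\pi4,\tfrac{7\pi}4].\tag{2.2}$$
Such an arc joins $(x,0)$ to $(x',0)$, where $x'=x+2\pi c$, and has length
$$S_*(x,x')=\pi+\frac{(x'-x)^2}{4\pi}.$$
Put $\omega_*=2\pi c_*$. Since $c_*$ is a quadratic irrational, $|e^{ij\omega_*}-1|\ge 1/(C|j|)$ for $j\neq0$.

Consider the function
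$$Z_*=\exp\Big(i\big(x-\tfrac{\pi}{4\sqrt2}\big)-i\sqrt2\,(y-\tfrac12)-(y-\tfrac12)^2\Big).$$
Along (2.2) with $c=c_*$ we have $\log Z_*=ix+f(t)$, where
$$f(t)=i\Big(\tfrac{t+1}{\sqrt2}-\sin(t+\tfrac\pi4)\Big)-\tfrac12\Big(\sin(t+\tfrac\pi4)-\tfrac1{\sqrt2}\Big)^2 .$$
On $I$ we have $\operatorname{Re}f<0$ except at $0$ and $\pi/2$, and
$$f(0)=f'(0)=0,\qquad f''(0)=-\tfrac12+\tfrac i{\sqrt2},\qquad f'(\tfrac\pi2)=i\sqrt2 .\tag{2.3}$$

For $m\ge1$ and $N\in\mathbb R$, write $\frac12\int e^{Ny}Z_*^m\,dt=e^{imx}J_m(c)$ for the integral along (2.2), and set
$$\mu_m=imJ_m(c_*)-\frac{1-e^{-im\omega_*}}{2\pi}J_m'(c_*).$$

**Lemma 1.** *There is $N\in\mathbb R$ such that $\mu_m\ne0$ for all $m\ge1$.*

*Proof.* Fix $m$ and let $N\to+\infty$. The integral concentrates at the maximum of $y$. Laplace's method gives $J_m(c_*)\neq0$ and $J_m'(c_*)\sim-NJ_m(c_*)$. Since $e^{-im\omega_*}\ne1$, it follows that $\mu_m\neq0$ for large $N$. As $\mu_m$ is entire in $N$, only countably many values of $N$ are excluded altogether. ∎

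Fix such an $N$. Using isothermal coordinates and the logarithm, choose two disjoint analytic copies $\mathbb A_0,\mathbb A_1\subset M$ of $\mathbb A$ on which $g_0=\lambda\,(dx^2+dy^2)$. Choose smooth functions $F>0$, $\chi_\nu$, $Z_\nu$ on $M$, for $\nu=0,1$, such that $|Z_\nu|\le1$ and, near $\mathbb A_\nu$,
$$\lambda F=1-y^2,\qquad\lambda\chi_\nu=e^{Ny},\qquad Z_\nu=Z_*,\qquad\chi_{1-\nu}=Z_{1-\nu}=0 .$$

These functions can be approximated by functions analytic on $M$, uniformly on $M$ and uniformly on a *fixed* complex neighbourhood $\mathcal N$ of $\mathbb A_0\cup\mathbb A_1$. Indeed, embed $M$ analytically in a Euclidean space [9], extend the functions by an analytic retraction and a cut-off, and convolve with Gaussians. Convergence on a complex neighbourhood of the annuli follows by moving the contour of integration.

From now on $F,\chi_\nu,Z_\nu$ denote such approximations, with $F$ real and with error at most $\eta$. The small number $\eta$ will be fixed in §2.4. The constants $C$, and those in $O(\cdot)$, depend neither on $\eta$ nor on the approximations.

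Let $\rho,\kappa>0$ be small constants, chosen in Lemma 2. Call a plane domain *admissible* if it has the form
$$U=\{z:\log|z|<R(\arg z)\},\qquad R\ \text{$\kappa$-Lipschitz},\quad 3\rho\le R\le7\rho .$$
A *control* is a pair $u=(u_0,u_1)$, where $u_\nu$ is holomorphic near the closure of an admissible domain $U_\nu$. We let $|u|$ be the largest modulus of a derivative of order at most $10$ of $u_\nu$ on $\overline U_\nu$. If $|u|\le\eta$, then
$$g_u=\Big(F+2\operatorname{Re}\sum_\nu\chi_\nu\,u_\nu(Z_\nu)\Big)g_0\tag{2.4}$$
is a real analytic metric on all of $M$. On each annulus its conformal factor is
$$\Lambda=\lambda F+\lambda\sum_\nu\big(\chi_\nu u_\nu(Z_\nu)+\chi_\nu^*u_\nu^*(Z_\nu^*)\big).$$

### 2.2. Complex geodesic arcs

We work on the universal cover of one annulus and drop its index. We parametrize complex geodesics by their point of tangency with a level curve of $Z$. Let
$$B=\{b=(w,y):\ \operatorname{Re}w\ge-\rho,\ \ e^w\in\overline U,\ \ |y-\tfrac12|\le r\}.$$
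For $b\in B$, consider the point with second coordinate $y$ at which $\log Z=w$. Let $q(b,t)$ be the solution of (2.1) that starts there at $t=0$, tangent to the level curve of $Z$, with velocity near $(\frac1{\sqrt2},\frac12)$.

**Lemma 2.** *There are $\rho,\kappa,r,t_0>0$ and $0<c_0\le\rho/2$ such that the following holds when $\eta$ is small and $|u|\le\eta$.*

1. *The solution $q(b,\cdot)$ continues along a path $\Gamma_b\supset[-t_0,t_0]$ and joins a point $(x,0)$ to a point $(x',0)$. Along it $|Z^*|\le e^{\rho-\operatorname{Re}w}$, and*
$$\begin{aligned}&\log Z=w+t^2\varphi(b,t),\quad\operatorname{Re}\varphi\le-c_0,\quad|t^2\varphi|\le\rho&&\text{on }[-t_0,t_0],\\&\operatorname{Re}\log Z\le\operatorname{Re}w-c_0&&\text{on the rest of }\Gamma_b.\end{aligned}\tag{2.5}$$
*If $e^w$ lies in the closure of an admissible domain, so do all the values of $Z$ along the arc.*

2. *The functions $q,\varphi,x,x'$ and the ends of $\Gamma_b$ are holomorphic in $b$. They differ from those of the model by $O(\eta)$, with derivatives up to order $6$. The map $b\mapsto(x,x')$ is uniformly bi-Lipschitz onto a set $\mathcal D\subset\mathbb C^2$.*

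3. *The function $S(x,x')=\int_{\Gamma_b}\Lambda\,dt$ is holomorphic on $\mathcal D$, and $S=S_*+O(\eta)$ in $C^5$. At real points near the line $x'=x+\omega_*$, it is the length of the real geodesic arc close to (2.2). Its first variation in $\Lambda$, at fixed $(x,x')$, is $\frac12\int_{\Gamma_b}\delta\Lambda\,dt$.*

*Proof.* Choose $\rho$ so small that the model arcs with $|\operatorname{Im}x|\le8\rho$, with $c$ near $c_*$ and with $t$ near $I$ stay in a compact subset of $\mathcal N$. Take a thin rectangle around $I$ on which $\operatorname{Re}f$ and $\operatorname{Re}f^*$ are at most $\rho/2$.

Inside this rectangle, push $I$ slightly upwards near $\pi/2$. By (2.3) we obtain a path $\Gamma$ with $\operatorname{Re}f<0$ on $\Gamma\setminus\{0\}$. In the model with $y=\frac12$ we have $\log Z=w+f$ and $\log Z^*=-w+f^*$. Hence the inequalities in (1) hold there, with room to spare, for suitable $t_0$ and $c_0$.

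Now take $r$ small, and then $\kappa$ small. For small $\kappa$, (2.5) implies the last assertion of (1). Near $t=0$ the point $\log Z$ moves in a fixed cone pointing to the left, and elsewhere the drop $c_0$ exceeds the oscillation of $R$.

As long as a solution along $\Gamma$ satisfies $Z\in\overline U$ and $|Z^*|\le e^{2\rho}$, the function $\Lambda-(1-y^2)$ is $O(\eta)$ along it, with ten derivatives. By Gronwall's inequality the solution is then $O(r+\eta)$-close in $C^2$ to the model arc. The derivative of $\log Z$ at $t=0$ vanishes exactly, so Taylor's formula gives (2.5). The solution therefore never leaves this region, and it exists along all of $\Gamma$.

At the ends of $I$ the coordinate $y$ of the model has simple zeroes. We move the ends of $\Gamma$ to the nearby zeroes, and this defines $\Gamma_b$. The variational equations give the estimates in (2).

In the model, the tangency condition at height $y$ gives
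$$c(y)=\sqrt{1-y^2}\,\frac{s}{\sqrt{1+s^2}},\qquad s=\sqrt2-2i(y-\tfrac12),$$
so $\operatorname{Im}c'(\frac12)\neq0$. Moreover $x+iw$ depends only on $y$, and $x'-x=2\pi c(y)$. Thus the model map is bi-Lipschitz for small $r$. Any two points of $B$ are joined in $B$ by a path of length comparable to their distance, so this property survives a $C^1$-small perturbation.

For real $(x,x')$ near the given line, the implicit function theorem gives a real geodesic arc near (2.2). It extends holomorphically to the rectangle, where $|Z|$ and $|Z^*|$ stay below $e^{2\rho}$. Along it $\log Z$ has a unique critical point near $t=0$. So this arc is one of the $q(b,\cdot)$, and Cauchy's theorem identifies $S$ with its length. The last formula is the first variation of $\int\dot q\cdot dq$ at fixed energy and endpoints. ∎

Write $S_1,S_2$ for the partial derivatives of $S$. They equal $-\dot x$ at the initial point and $\dot x$ at the final point. Hence consecutive real arcs with endpoints $x_k$ form a smooth geodesic exactly when
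$$S_1(x_k,x_{k+1})+S_2(x_{k-1},x_k)=0 .\tag{2.6}$$

### 2.3. Configurations and their defect

A *configuration of width $\sigma\in[4\rho,5\rho]$* consists of a control $u$ and, for each $\nu$, a real number $\omega_\nu$ and a function $\psi_\nu$. We require the following, again dropping the index.

- The function $\psi-\mathrm{id}$ is $2\pi$-periodic, real on $\mathbb R$, and holomorphic near the strip $|\operatorname{Im}\theta|\le\sigma$.
- The *size*, which is the maximum of $|u|$, $|\omega-\omega_*|$ and the $C^{10}$ norm of $\psi-\mathrm{id}$ on the strip, is at most $\eta$.
- The point $P(\theta)=(\psi(\theta),\psi(\theta+\omega))$ lies in the interior of $\mathcal D$ for $-\sigma\le\operatorname{Im}\theta\le0$.

Its *defect* is the pair $\mathcal E=(\mathcal E_0,\mathcal E_1)$ given by
$$\mathcal E_\nu(\theta)=\psi'(\theta)\big[S_1(P(\theta))+S_2(P(\theta-\omega))\big].$$
This function is real on $\mathbb R$, so it extends to the whole strip by reflection. Its mean equals the mean of $\frac d{d\theta}S(P(\theta))$, which is zero.

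For real periodic functions of mean zero we use the norm
$$\|v\|_\sigma=\sum_{j\ge1}|\hat v(j)|e^{j\sigma},$$
and for pairs we add the norms. On the strip of width $\sigma$ we have $\sup|v|\le2\|v\|_\sigma$ and $\|v\|_{\sigma-d}\le d^{-1}\sup|v|$.

Let $\zeta(\theta)$ be the $w$-coordinate of $P(\theta)$. By Lemma 2, $\zeta=i\theta+O(\eta)$ in $C^5$. For $\frac72\rho\le s\le\sigma$, let $V_s$ be the domain bounded by the curve $e^{\zeta(\theta)}$, $\operatorname{Im}\theta=-s$. It is admissible, and $\overline V_\sigma\subset U$. Its boundary is at distance at least $(\sigma-s)/2$ from that of $V_\sigma$.

Consequently, for $-(\sigma-d)\le\operatorname{Im}\theta\le0$, the point $P(\theta)$ is at distance at least $d/C$ from $\partial\mathcal D$. This remains true if $U$ is replaced by $V_{\sigma-d/2}$. We will use it in the following form.

> **(∗)** A change of $u$, $\psi$ or $\omega$ by at most $d/C$ leaves a configuration of width $\sigma-d$, provided the size stays at most $\eta$. The change of $u$ need only be defined near $\overline V_{\sigma-d/2}$. A change of $\omega$ by $\Delta$ changes the defect by at most $C|\Delta|/d$ in $\|\cdot\|_{\sigma-d}$.

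The next statement is the invariant curve theorem, with an arbitrarily small loss of width. We follow the proof of Levi and Moser [13].

**Proposition 1.** *For $d>0$ and $0<\gamma\le\eta/2$ there is $\varepsilon>0$ with the following property. Take a configuration of size at most $\eta/2$ and width $\sigma\ge4\rho+d$. Suppose that, for one index $\nu$, we have $\omega_\nu=\omega_*$ and $\|\mathcal E_\nu\|_\sigma\le\varepsilon$. Then, changing only $\psi_\nu$, by at most $\gamma$ in $C^{10}$, we obtain a configuration of width $\sigma-d$ with $\mathcal E_\nu=0$.*

*Proof.* Write $\mathcal E_\nu=\psi'E(\psi)$, and let the superscripts $\pm$ denote the shifts by $\pm\omega_*$. Put
$$Q=S_{12}(P)\,\psi'(\psi')^+=-\tfrac1{2\pi}+O(\eta).$$
Since $E'=DE[\psi']$, direct computation gives
$$\psi'\,DE[\psi'h]=h\,\psi'E'+Q\,(h^+-h)-Q^-(h-h^-).$$

Solve $z-z^-=-\mathcal E_\nu$ by Fourier series, choosing the additive constant so that $z/Q$ has mean zero. Then solve $h^+-h=z/Q$. The Diophantine condition gives $|h|\le C\delta^{-4}\varepsilon$ on the strip of width $\sigma-2\delta$. By (∗) and Taylor's formula,
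$$E(\psi+\psi'h)=hE'+O(\sup|h|^2).$$
So, losing $O(\delta)$ in width, we replace $\varepsilon$ by $C\delta^{-D}\varepsilon^2$, for an absolute exponent $D$.

Iterate with $\delta_n$ a small fixed multiple of $2^{-n}d$. For small $\varepsilon$ the errors decay doubly exponentially. By Cauchy's estimates, the corrections are summable in $C^{10}$ on the final strip, with sum as small as we wish. ∎

### 2.4. Prescribing the defect

We now keep $\psi$ and $\omega$ fixed and vary the metric. By Lemma 2, the derivative of the defect in the direction of a control $k$ is the real-linear operator
$$Lk=\psi'(\theta)\big[X_1(P(\theta))+X_2(P(\theta-\omega))\big],\tag{2.7}$$
where $X_1,X_2$ are the partial derivatives of
$$X(x,x')=\frac12\int_{\Gamma_b}\lambda\sum_\nu\big(\chi_\nu k_\nu(Z_\nu)+\chi_\nu^*k_\nu^*(Z_\nu^*)\big)\,dt .$$
If each $k_\nu$ is holomorphic on the corresponding domain $V_\sigma$, then $Lk$ is defined on the open strip of width $\sigma$. The key point is that $L$ can be inverted on exactly this domain.

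**Lemma 3.** *If $\eta$ is small enough, the following holds for every configuration. For every pair $v$ with $\|v\|_\sigma<\infty$ there are functions $k_\nu$, holomorphic on the domains $V_\sigma$, such that $Lk=v$ and $\sup|k_\nu|\le C\|v\|_\sigma$.*

*Proof.* Fix $\nu$. On $\overline V_\sigma\cap\{|z|\ge e^\rho\}$ define $\Phi$ by
$$\Phi(e^{\zeta(\theta)})=e^{i\theta},$$
so that $\Phi=z+O(\eta)$ in $C^5$. Let $G_m$ be the principal part of the Laurent series of $\Phi^m$ on the circle $|z|=e^\rho$. The Faber function $f_m=\Phi^m-G_m$ is holomorphic near $\overline V_\sigma$. Cauchy's formula and the maximum principle give
$$\begin{aligned}|G_m|,\ |G_m'|,\ |G_m''|&\le Ce^{2m\rho}&&\text{for }|z|\ge e^{2\rho},\\|f_m|&\le Ce^{3m\rho}&&\text{for }|z|\le e^{2\rho},\\|f_m|&\le Ce^{ms}&&\text{on }V_s.\end{aligned}\tag{2.8}$$

For $\xi\in\mathbb C$, let $k$ have $\nu$-th component $\xi f_m$ and other component zero. We will find numbers $\ell_m$ with $|\ell_m|\ge1/C$ such that
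$$\big\|Lk-2\operatorname{Re}(\xi\ell_me^{im\theta})\big\|_\sigma\le\tfrac12|\xi\ell_m|e^{m\sigma}.\tag{2.9}$$
Here the subtracted function is placed in the $\nu$-th component.

This suffices. Define $Tv$ by $(Tv)_\nu=\sum_{m\ge1}\hat v_\nu(m)\ell_m^{-1}f_m$. By (2.8), $\sup|Tv|\le C\|v\|_\sigma$. By (2.9), $\|LT-\mathrm{id}\|\le\frac12$. We then take $k=T(LT)^{-1}v$.

We prove (2.9) by computing on the line $\operatorname{Im}\theta=-\sigma$. For a periodic function $H$ on this line, the Cauchy–Schwarz inequality gives
$$\sum_j|\hat H(j)|e^{j\sigma}\le Ce^{m\sigma}\|e^{-im\theta}H\|_{C^1}.\tag{2.10}$$
On the annulus $\mathbb A_\nu$ write $Lk=\xi A_m+\bar\xi B_m$, according to the two terms of $X$.

*Step 1: negligible terms for large $m$.* Along the arcs in question $|Z^*|<1$. By (2.8), $B_m=O(e^{3m\rho})$ in $C^1$. The same bound, times $|\xi|$, holds for $Lk$ on the other annulus, where $|Z_\nu|\le\eta$. Since $\sigma\ge4\rho$, these terms contribute $o(|\xi|e^{m\sigma})$ to (2.9).

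*Step 2: the main term for large $m$.* Let $\Theta=\zeta^{-1}$, so that $i\Theta'=1+O(\eta)$. On $[-t_0,t_0]$ we have $|Z|\ge e^{2\rho}$, and (2.5) gives
$$\Phi(Z)^m=e^{im\Theta(w)}e^{mt^2\tilde\varphi(b,t)},\qquad\tilde\varphi=\varphi\int_0^1i\Theta'(w+st^2\varphi)\,ds .$$
Here $\operatorname{Re}\tilde\varphi\le-c_0/2$, and $\tilde\varphi$ is bounded in $C^3$. On the rest of the path, $Z\in V_{\sigma-c_0/2}$. Using (2.8), we obtain
$$\frac12\int_{\Gamma_b}\lambda\chi f_m(Z)\,dt=e^{im\Theta(w)}I_m(b)+R_m(b),\qquad I_m=\frac12\int_{-t_0}^{t_0}\lambda\chi\,e^{mt^2\tilde\varphi}\,dt .$$
At the points $P(\theta)$, the remainder $R_m$ and its first two derivatives are $O(e^{m(\sigma-c_0/4)})$.

Substitute $t=s/\sqrt m$ in $I_m$. By Gaussian domination, $\sqrt m\,I_m$ converges, with two derivatives in $b$ and uniformly over configurations, to
$$\alpha(b)=\tfrac12(\lambda\chi)(q(b,0))\sqrt{\pi/(-\tilde\varphi(b,0))}.$$
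As a function of $\theta$, this is $\alpha_*+O(\eta)$ in $C^1$, where
$$\alpha_*=\tfrac12e^{N/2}\sqrt{2\pi/(-f''(0))}\ne0 .$$

Put $\beta(\theta)=\psi'(\theta+\omega)\,\partial_{x'}[\Theta(w)]$, evaluated at $P(\theta)$. Since $\Theta(w)=\theta$ at $P(\theta)$, differentiation in $\theta$ gives $\psi'(\theta)\,\partial_x[\Theta(w)]=1-\beta(\theta)$. Substituting in (2.7), we find
$$\frac{e^{-im\theta}A_m}{i\sqrt m}=(1-\beta(\theta))\alpha(\theta)+e^{-im\omega}\beta(\theta-\omega)\alpha(\theta-\omega)+o(1)$$
in $C^1$.

In the model, $w$ is the critical value of $\log Z_*$ along (2.2). Its derivative in $c$ at $c_*$ can therefore be computed at the fixed time $t=0$, and equals $i(\frac\pi4+1)$. As $x'=x+2\pi c$, we get
$$\beta=\beta_*+O(\eta)\ \text{ in }C^1,\qquad\beta_*=\tfrac18+\tfrac1{2\pi}<\tfrac12 .$$
Set
$$\ell_m=i\sqrt m\,\alpha_*\big(1-\beta_*+\beta_*e^{-im\omega}\big).$$
Then $|\ell_m|\ge\sqrt m\,|\alpha_*|(1-2\beta_*)$. By (2.10), inequality (2.9) holds for all $m>m_0$ and all small $\eta$, with $m_0$ independent of $\eta$.

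*Step 3: the remaining modes.* For $m\le m_0$ we have $f_m=z^m+O(\eta)$ in $C^3$. Comparing (2.7) with the model gives, in $C^1$,
$$A_m=\mu_me^{im\theta}+O(\eta),\qquad B_m=\bar\mu_me^{-im\theta}+O(\eta).$$
On the other annulus $Lk=O(\eta|\xi|)$, because $\chi_\nu=O(\eta)$ there. Take $\ell_m=\mu_m$, which is nonzero by Lemma 1. After decreasing $\eta$, (2.9) holds for these finitely many $m$ as well. ∎

We now fix $\eta$.

**Proposition 2.** *For $d>0$ and $0<\gamma\le\eta/2$ there is $\varepsilon>0$ with the following property. Take a configuration of size at most $\eta/2$ and width $\sigma\ge4\rho+d$. Let $e$ be a pair of real trigonometric polynomials of mean zero with $\|\mathcal E-e\|_\sigma\le\varepsilon$. Then there is a control $u'$, on admissible domains $U'_\nu\subset U_\nu$, with $|u'-u|\le\gamma$, which together with the same $\psi_\nu,\omega_\nu$ forms a configuration of width $\sigma-d$ and defect $e$.*

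*Proof.* Solve $Lk=e-\mathcal E$ by Lemma 3 and restrict $k$ to $\overline V_{\sigma-\delta}$. There $|k|\le C\delta^{-10}\varepsilon$. If this is at most $\delta/C$, then by (∗) the controls $u+sk$, for $0\le s\le1$, give configurations of width $\sigma-2\delta$.

Differentiating (2.1) twice in $s$ shows that the second $s$-derivative of their defect is $O(|k|^2)$. The defect $\mathcal E'$ of $u+k$ therefore satisfies
$$\|\mathcal E'-e\|_{\sigma-3\delta}\le C\delta^{-21}\varepsilon^2 .$$

Repeat this with $\delta_n=2^{-n}d/9$, for $n\ge1$, each time applying Lemma 3 to the current configuration. The total loss of width is $d/3$. For small $\varepsilon$ the errors decay doubly exponentially, and the sum of the norms of the corrections is as small as we wish.

In particular, the successive functions $\zeta$ differ from the initial one by much less than $d$. All the successive domains thus contain the initial $V_{\sigma-d/2}$. Take for $U'$ the initial $V_{\sigma-2d/3}$ and for $u'$ the limit of the controls. By (∗) this gives a configuration of width $\sigma-d$, and by continuity its defect is $e$. ∎

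### 2.5. The construction

A defect of a suitable shape produces many hyperbolic geodesics.

**Lemma 4.** *Suppose that $\omega_\nu=2\pi p/q$ in lowest terms and that $\mathcal E_\nu=\tau\sin K\theta$, where $\tau>0$ and $K$ is a positive multiple of $q$. Then $g_u$ has at least $K/q$ distinct prime hyperbolic closed geodesics of length less than $5q$.*

*Proof.* Take $\theta_0\in\frac{2\pi}K\mathbb Z$, and put $\theta_k=\theta_0+k\omega_\nu$ and $x_k=\psi(\theta_k)$. The defect vanishes at every $\theta_k$, so (2.6) holds, and $x_{k+q}=x_k+2\pi p$. We obtain a closed geodesic of length $q(\frac32\pi+O(\eta))<5q$.

It crosses $y=0$ upwards at $q$ distinct points, so it is prime. All these geodesics have $\dot x>0$, and different classes of $\theta_0$ modulo $2\pi/q$ give different crossing points. There are thus $K/q$ geometrically distinct ones.

The linearized return map is described by the linearization of (2.6):
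$$H_k\xi_k+s_k\xi_{k+1}+s_{k-1}\xi_{k-1}=0,$$
where
$$s_k=S_{12}(x_k,x_{k+1})<0,\qquad H_k=S_{11}(x_k,x_{k+1})+S_{22}(x_{k-1},x_k).$$
Differentiating the defect at $\theta_k$ shows that the positive periodic sequence $v_k=\psi'(\theta_k)$ satisfies
$$H_kv_k+s_kv_{k+1}+s_{k-1}v_{k-1}=\tau K/v_k>0 .$$

A multiplier of modulus one would give a nonzero complex solution $\xi$ with $|\xi_{k+q}|=|\xi_k|$. At an index maximizing $|\xi_k|/v_k$ we would have
$$H_k|\xi_k|\le\frac{|\xi_k|}{v_k}\big(|s_k|v_{k+1}+|s_{k-1}|v_{k-1}\big)<H_k|\xi_k|,$$
which is impossible. ∎

*Proof of Theorem 1.* For $j\ge0$ put $d_j=2^{-j}\rho/20$ and $\gamma_j=2^{-j}\eta/20$. Let $\varepsilon_j$ be the threshold of Proposition 1 for $(d_j,\gamma_j)$.

Call a fraction $p/q$ *$j$-close* if $|2\pi p/q-\omega_*|\le\eta/4$ and if, by (∗), replacing $2\pi p/q$ by $\omega_*$ costs at most $d_j$ in width and $\varepsilon_j/2$ in defect. This holds for all fractions near enough to $c_*$, independently of the configuration.

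We construct configurations $\mathcal C_j$, for $j\ge1$, with the following properties:

- the defect is zero;
- for $\nu\equiv j\pmod 2$ we have $\omega_\nu=2\pi p_j/q_j$, where $p_j/q_j$ is $j$-close and in lowest terms;
- for the other index the rotation number is $\omega_*$.

*The first configuration.* Start with $u=0$ on the disks of radius $e^{6\rho}$, with $\psi_\nu=\mathrm{id}$, $\omega_\nu=\omega_*$ and width $5\rho-d_0$. The defect tends to zero as the approximations of §2.1 improve, while the thresholds in our propositions do not change. Fix approximations good enough that Proposition 1 applies to both indices. Next replace $\omega_1$ by a sufficiently close $2\pi p_1/q_1$, and apply Proposition 2 with $e=0$. Using $(d_0,\gamma_0)$ in each of these steps, we obtain $\mathcal C_1$.

*From $\mathcal C_j$ to $\mathcal C_{j+1}$.* Let $\nu\equiv j$ and $\nu'=1-\nu$. Choose $0<\gamma_j'\le\gamma_j$, subject to the stability requirement stated below. Let $\varepsilon$ be the threshold of Proposition 2 for $(d_j,\gamma_j')$.

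1. Replace $\omega_{\nu'}$ by $2\pi p_{j+1}/q_{j+1}$, where the fraction is $(j+1)$-close and $q_{j+1}>q_j$. Take it so near $c_*$ that, after a loss $d_j$ of width, the defect has norm at most $\varepsilon/2$.

2. Put $K=q_j\lceil a(5q_{j+1})\rceil$, $e_\nu=\tau\sin K\theta$ and $e_{\nu'}=0$. Take $\tau>0$ so small that $\|e\|_{5\rho}\le\frac12\min(\varepsilon,\varepsilon_j)$, and apply Proposition 2. By Lemma 4, the new metric has a finite family $\mathcal G_j$ of at least $a(5q_{j+1})$ prime hyperbolic closed geodesics of length less than $5q_j$.

3. Replace $\omega_\nu$ by $\omega_*$. Now $\mathcal E_\nu$ has norm at most $\varepsilon_j$, and Proposition 1 removes it. This step changes neither the metric nor the defect on the other annulus. The result is $\mathcal C_{j+1}$.

Stage $j$ costs at most $4d_j$ in width and increases the norms of $u$ and $\psi-\mathrm{id}$ by at most $\gamma_j$ each. So the width always exceeds $\frac92\rho$ and the size stays below $\eta/2$, as the propositions require.

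The geodesics in $\mathcal G_j$ are hyperbolic. Hence there is $\delta_j>0$ such that they persist when the control changes by at most $\delta_j$ on the disk $|z|\le e^{3\rho}$. They remain distinct, prime, hyperbolic and of length less than $5q_j$. The stability requirement is that $\gamma_i'\le2^{-i}\delta_j$ for all $j<i$.

Every admissible domain contains the open disk of radius $e^{3\rho}$, and the controls converge uniformly there to a holomorphic pair $u$. This disk contains the compact sets $Z_\nu(M)$. Therefore (2.4) defines a real analytic metric $g$ conformal to $g_0$, and all the families $\mathcal G_j$ persist in it.

Finally, let $T\ge5q_1$ and choose $j$ with $5q_j\le T<5q_{j+1}$. Then
$$N_g(T)\ge N_g(5q_j)\ge a(5q_{j+1})\ge a(T).\qquad∎$$

## 3. Totally geodesic spheres: proof of Theorem 2

Theorem 2 follows from Theorem 1, applied to the two-sphere, and the extension result below. We use Cartan's Theorems A and B for real analytic manifolds [8, 9]: a coherent analytic sheaf is generated by its global sections, and its higher cohomology vanishes.

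**Proposition 3.** *Let $M$ be a closed real analytic manifold of dimension $n\ge3$, and let $g$ be an analytic metric on $S^2$. There is an analytic metric $G$ on $M$ such that $N_G(T)\ge N_g(T)$ for all $T$.*

*Proof.* Identify $S^2$ with a round sphere $\Sigma$ in an analytic coordinate ball of $M$. A neighbourhood of $\Sigma$ is analytically a product $\Sigma\times\{z\in\mathbb R^{n-2}:|z|<\epsilon\}$. On it consider
$$G_0=(1+|z|^2)\,g+|dz|^2 .$$
The sphere $\Sigma$ is totally geodesic, being the fixed set of the isometry $z\mapsto-z$. Along a unit speed geodesic of $\Sigma$, the Jacobi equation splits into that of $g$ and the equation $\ddot z=z$. Hyperbolic closed geodesics of $g$ are therefore hyperbolic for $G_0$. The same is true for any metric with the same $2$-jet along $\Sigma$, so it remains to find such a metric that is analytic on all of $M$.

Let $\mathcal I$ be the ideal sheaf of $\Sigma$, which is coherent. Theorem B gives a global analytic symmetric tensor $G_1$ congruent to $G_0$ modulo $\mathcal I^3$. Theorem A and compactness give global analytic functions $h_1,\dots,h_l$ that generate $\mathcal I^3$ at every point.

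Let $G_2$ be a smooth metric on $M$ equal to $G_0$ near $\Sigma$. A partition of unity gives smooth symmetric tensors $T_i$ with $G_2-G_1=\sum h_iT_i$. Approximate the $T_i$ uniformly by analytic symmetric tensors $\widetilde T_i$. Then
$$G=G_1+\sum h_i\widetilde T_i$$
is analytic, is positive definite if the approximation is close enough, and has the required $2$-jet. ∎
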